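# Sharp asymmetry of Outer space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Francaviglia and Martino proved that folding paths in a thick part of Outer space $CV_n$ are quasi-geodesics for the symmetrized Lipschitz metric. Work of Algom-Kfir and Bestvina removes the thickness hypothesis, with a constant of order $8^n$. We show that every directed geodesic is a $(3n-4,0)$-quasi-geodesic, and that $3n-4$ is optimal. We also determine the large-scale asymmetry constant, which is $2n-2$ for $n\ge3$. We deduce that the Handel–Mosher constant equals $2n-2$ for $n\ge 3$, and we answer two questions of Ladra, Silva and Ventura on the length of the inverse of a free group automorphism.

## 1. Introduction

Let $F_n=\langle a_1,\dots,a_n\rangle$ with $n\ge2$. For a marked metric graph $G$, let $\ell_G(\gamma)$ be the length of the immersed loop representing the conjugacy class $\gamma$. Put
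$$\Lambda(G,H)=\sup_{\gamma\ne1}\frac{\ell_H(\gamma)}{\ell_G(\gamma)}.$$
Outer space $CV_n$ consists of the marked metric graphs of volume one. It carries the Lipschitz metric $d_R=\log\Lambda$ and the symmetric metric $d(X,Y)=d_R(X,Y)+d_R(Y,X)$. The $\varepsilon$-thick part consists of the graphs with no loop shorter than $\varepsilon$.

Write $|w|$ for reduced word length and $|w|_c$ for cyclically reduced length. For $\phi\in\operatorname{Aut}(F_n)$ put $\|\phi\|=\sum_i|\phi(a_i)|$. For $\Phi\in\operatorname{Out}(F_n)$ put
$$\|\Phi\|=\min_{\phi\in\Phi}\|\phi\|,\qquad \Lambda(\Phi)=\sup_{w\neq 1}\frac{|\Phi(w)|_c}{|w|_c},\qquad \lambda(\Phi)=\lim_{k\to\infty}\Lambda(\Phi^k)^{1/k}.$$
For fully irreducible $\Phi$, the number $\lambda(\Phi)>1$ is the usual expansion factor [BH].

### Previous results

The following are, to my knowledge, the best known results.

**Quasi-geodesics.** Francaviglia and Martino [FM, §7] proved that folding paths in the $\varepsilon$-thick part are $d$-quasi-geodesics, with constants depending on $\varepsilon$ and $n$. They asked whether thickness is needed [FM, §9.1]. Algom-Kfir and Bestvina [AB] found an $\operatorname{Out}(F_n)$-invariant function $\Psi$ such that
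$$d_R(Y,X)\le A\,d_R(X,Y)+\Psi(Y)-\Psi(X)\qquad\text{for all }X,Y\in CV_n, \tag{1}$$
with $A=A_n:=3\big((2^n-1)(2^{2n-1}-1)+1\big)$. As explained in §2.3, this implies that all $d_R$-geodesics are $(A_n,0)$-quasi-geodesics for $d$.

**Expansion factors.** Handel and Mosher [HM] proved that
$$C_n=\sup\left\{\frac{\log\lambda(\Phi^{-1})}{\log\lambda(\Phi)}:\Phi\text{ fully irreducible}\right\}$$
is finite, and [AB] gives $C_n\le A_n$. Dowdall, Kapovich and Leininger [DKL] proved $\limsup C_n=\infty$.

**Lengths of inverses.** Ladra, Silva and Ventura [LSV] introduced
$$\alpha_n(N)=\max_{\|\phi\|\le N}\|\phi^{-1}\|,\qquad \beta_n(N)=\max_{\|\Phi\|\le N}\|\Phi^{-1}\|.$$
They determined the growth of both functions for $n=2$. For $n\ge3$ they proved $\alpha_n(N)\gtrsim N^n$ and $N^{n-1}\lesssim\beta_n(N)\lesssim N^{M_n}$ for some $M_n$. They asked for the exact growth, and whether $\alpha_n$ has a polynomial upper bound.

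### New results

**Theorem A.** Let $n\ge2$.

1. Inequality (1) holds with $A=3n-4$ and an $\operatorname{Out}(F_n)$-invariant function $\Psi$.
2. Every $d_R$-geodesic from $X$ to $Y$ has $d$-length at most $(3n-4)\,d(X,Y)$. Thus, parametrized by $d$-arclength, it is a $(3n-4,0)$-quasi-geodesic.

The constant $3n-4$ is optimal in both statements.

If an additive error is allowed in (1), the optimal constant drops.

**Theorem B.** Let $n\ge2$. There is an $\operatorname{Out}(F_n)$-invariant function $\Psi'$ on $CV_n$, bounded on each thick part, such that
$$d_R(Y,X)\le(2n-2)\,d_R(X,Y)+\Psi'(Y)-\Psi'(X)+\log(2n-1)$$
for all $X,Y$. For $n\ge3$ the coefficient $2n-2$ is optimal, even on a single orbit and with an arbitrary additive constant.

**Theorem C.** Every $\Phi\in\operatorname{Out}(F_n)$ satisfies $\lambda(\Phi^{-1})\le\lambda(\Phi)^{2n-2}$. For $n\ge3$ we have $C_n=2n-2$.

**Theorem D.** If $\phi\in\operatorname{Aut}(F_n)$ and $N_i=|\phi(a_i)|$, then
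$$\|\phi^{-1}\|\le\sum_{i=1}^nN_i\prod_{k\ne i}N_k^2.$$
For $n\ge3$ we have $\alpha_n(N)\asymp N^{2n-1}$ and $\beta_n(N)\asymp N^{2n-2}$.

For example, in rank three the bound $C_3\le654$ becomes $C_3=4$.

### Tools and sources

We use the following standard facts.

* **(F1)** $\Lambda(G,H)$ is the least Lipschitz constant of a marking-preserving map $G\to H$ [FM, §3].
* **(F2)** Any two points of $CV_n$ are joined by a $d_R$-geodesic made of finitely many segments, each in a closed simplex [FM, §5], [AB, §1.2].
* **(F3)** Suppose a homotopy equivalence of finite connected graphs sends edges to edges, and its target has no vertices of valence one. Then it is a composition of *folds* and an isomorphism. Here a fold identifies two edges with the same initial vertex and distinct terminal vertices [St].
* **(F4)** If $\alpha\in\operatorname{Aut}(F_n)$ and the product $uv$ is reduced, then at most $n\|\alpha\|$ letters cancel from each factor of $\alpha(u)\alpha(v)$ [Co], [BFH, Lemma 3.1].

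The idea of correcting $d_R$ by a potential is from [AB]. The cone in §2 is the spin diagram cone in Manon's degenerations of the $SL_2$ character variety [Ma]. That picture, and Hadari's work on degree growth on this variety [Ha], suggested the proof of Theorem A. A closely related volume function on ribbon graphs is studied in [BCDGW]. Section 3 compares Whitehead graphs with the classical projection function of a convex body. The homological test for full irreducibility in §6 is in the style of Casson–Bleiler and Rivin [Ri].

## 2. Proof of Theorem A

### 2.1. The potential

Let $\Gamma$ be a trivalent marked graph. It has $D=3n-3$ edges. Let $C_\Gamma\subset\mathbb R_{\ge0}^D$ be the cone of edge weights $w$ such that, at every vertex, the weights $w_1,w_2,w_3$ of the three half-edges satisfy the triangle inequalities. This is a rational polyhedral cone with nonempty interior.

For an immersed loop $\gamma$, let $x(\gamma)$ be the vector counting its crossings of each edge. Then $x(\gamma)\in C_\Gamma$, because $w_1+w_2-w_3$ is twice the number of passages through the turn $\{1,2\}$.

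Conversely, let $w\in C_\Gamma$ have even integer entries. Draw $w_e$ strands along each edge $e$, and join $(w_1+w_2-w_3)/2$ of them across each turn $\{1,2\}$. This writes $w$ as a sum of vectors $x(\gamma)$. Hence these vectors generate the cone $C_\Gamma$.

Every marked metric graph $G$, of any volume, is given by some trivalent $\Gamma$ and a length vector $\ell\ge0$ whose zero set is a forest. Then $\ell_G(\gamma)=\langle\ell,x(\gamma)\rangle$. In particular $\ell$ is positive on $C_\Gamma\setminus\{0\}$, so
$$Z(G)=\int_{C_\Gamma}e^{-\langle\ell,w\rangle}\,dw$$
is finite and positive.

**Lemma 1.** $Z(G)$ does not depend on the choice of $\Gamma$.

*Proof.* Any two choices are related by Whitehead moves on edges of length zero. Let $e$ be such an edge. Let the other half-edges at its two ends have weights $a,b$ and $c,d$. The integrand does not involve $w_e$, and the constraint on $w_e$ is
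$$\max(|a-b|,|c-d|)\le w_e\le\min(a+b,c+d).$$
With $s=a+b+c+d$, this set has length
$$\max\big(0,\ \min(2a,2b,2c,2d,\,s-2a,s-2b,s-2c,s-2d)\big).$$
This expression is symmetric in $a,b,c,d$. So integrating first in $w_e$ gives the same result before and after the move. ∎

The function $Z$ does not depend on the marking, and $Z(tG)=t^{-D}Z(G)$.

### 2.2. The inequality

**Lemma 2.** For all $G,H$ and all $\gamma\neq1$,
$$\ell_G(\gamma)Z(G)\le\Lambda(G,H)^{D-1}\,\ell_H(\gamma)Z(H).$$

*Proof.* The inequality is unchanged when $G$ or $H$ is rescaled. Along a $d_R$-geodesic, $\Lambda$ is multiplicative. By (F2) we may therefore assume that $G$ and $H$ are given by length vectors $\ell,\ell'$ on the same trivalent graph $\Gamma$. Rescale so that $\Lambda(G,H)=1$. Since loops generate $C_\Gamma$, we have $\ell'\le\ell$ as linear functions on $C_\Gamma$.

Put $x=x(\gamma)$, and let $\pi$ be the orthogonal projection to $x^\perp$. The cone $C_\Gamma$ is closed, contains $x$, and contains no line. So its fibre over $y\in\pi(C_\Gamma)$ is a ray $b(y)+[0,\infty)x$ with $b(y)\in C_\Gamma$. Integrating along these rays gives
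$$\ell_G(\gamma)Z(G)=|x|\int_{\pi(C_\Gamma)}e^{-\langle\ell,b(y)\rangle}dy\ \le\ |x|\int_{\pi(C_\Gamma)}e^{-\langle\ell',b(y)\rangle}dy=\ell_H(\gamma)Z(H).\qquad∎$$

Taking the supremum of $\ell_G(\gamma)/\ell_H(\gamma)$ over $\gamma$ proves (1) with $A=D-1=3n-4$ and $\Psi=\log Z$.

### 2.3. Quasi-geodesics

Suppose (1) holds for some constant $A$ and some function $\Psi$. Sum (1) over a partition of a $d_R$-geodesic from $X$ to $Y$. This shows that its $d$-length is at most
$$(A+1)\,d_R(X,Y)+\Psi(Y)-\Psi(X).$$
Exchanging $X$ and $Y$ in (1) gives $\Psi(Y)-\Psi(X)\le A\,d_R(Y,X)-d_R(X,Y)$. So the $d$-length is at most $A\,d(X,Y)$.

This proves part 2. It also shows that optimality in part 2 implies optimality in part 1.

### 2.4. Optimality

Fix $0<\varepsilon<1$. Take a segment $J$ of length $\varepsilon$, with a loop of length $\varepsilon^2$ at each end. At each of $n-2$ distinct interior points of $J$, attach an edge of length $1$, called a leg, that ends in a loop of length $\varepsilon^2$. This is a trivalent graph $\Gamma$ of rank $n$.

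Its length function $\ell$ is the sum of the following $n+1+2(n-2)=D$ linear functions, all nonnegative on $C_\Gamma$:

* $\varepsilon^2w_e$, for each of the $n$ loop edges $e$;
* $\sum_{e\subset J}\ell_ew_e$;
* $\frac12(w_c+w_e-w_{e'})$ and $\frac12(w_c+w_{e'}-w_e)$, for each leg $c$ with adjacent edges $e,e'\subset J$.

Call them $v_1,\dots,v_D$, with $v_D$ of the first kind. For each $j$ there is a loop $\gamma_j$ with $v_j(\gamma_j)\ge\ell(\gamma_j)/(1+2\varepsilon)$. For the three kinds take, respectively, the loop $e$, the barbell with bar $J$, and the barbell joining the loop on $c$ to the appropriate end of $J$. Note that $v_j(\gamma_D)=0$ for $j<D$.

For small $t>0$, consider the piecewise linear path through the metrics
$$G_j=\ell-t(v_1+\dots+v_j),\qquad 0\le j\le D-1.$$
No loop gets longer along this path, and $\gamma_D$ has constant length. So $\Lambda=1$ from any point to any later point, and the path projects to a $d_R$-geodesic in $CV_n$.

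The loop $\gamma_j$ shows that $d(G_{j-1},G_j)\ge\log\big(1+t/(1+2\varepsilon)\big)$. On the other hand $G_{D-1}\ge(1-t)\ell$ on $C_\Gamma$, so $d(G_0,G_{D-1})\le-\log(1-t)$. Let $t\to0$ and then $\varepsilon\to0$. The ratio of $d$-length to distance tends to $D-1=3n-4$. This completes the proof of Theorem A. ∎

## 3. An inequality preserved by unfolding

### 3.1. Shadows of polytopes

Let $L$ be a full-dimensional convex polytope in a real vector space with a fixed Lebesgue measure. Put
$$Q_L(\xi)=\operatorname{vol}(L+[0,\xi])-\operatorname{vol}(L).$$
In Euclidean terms, $Q_L(\xi)$ is $|\xi|$ times the volume of the projection of $L$ to $\xi^\perp$. We need three properties.

* **(Q1)** If $L'\subset L$, then $Q_{L'}\le Q_L$.
* **(Q2)** If $L=L_1\times L_2$, then $Q_L(\xi_1,\xi_2)=Q_L(\xi_1,0)+Q_L(0,\xi_2)$.
* **(Q3)** If every interval $\{t:\zeta+t\xi\in L\}$ has length at most $s$, then $\operatorname{vol}L\le s\,Q_L(\xi)$.

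Properties (Q1) and (Q3) follow from the description by projections. Property (Q2) follows from Cauchy's formula $Q_L(\xi)=\frac12\sum_F\operatorname{area}(F)\,|\langle\xi,\mathbf n_F\rangle|$, where $F$ runs over the facets, because each facet normal $\mathbf n_F$ of a product lies in one of the two factors.

### 3.2. Cut systems and itineraries

Let $G$ be a finite connected metric graph of rank $n$, with any valences allowed. A *cut system* $V$ is a set of $n$ points in the interiors of edges whose complement is connected. Cutting $G$ at these points gives a metric tree $\widehat G$. The $i$-th point gives two leaves $i^-,i^+$ of $\widehat G$, called *terminals*.

We treat two settings at once. In the *free* setting, loops are considered up to free homotopy, and the set $I$ of terminals has $2n$ elements. In the *based* setting, loops and homotopies are based at a vertex $*$, which is counted as one more terminal.

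Let $E=\mathbb R^I/\mathbb R\mathbf 1$. Give it the Lebesgue measure obtained by setting any one coordinate to zero. Define the full-dimensional polytope
$$L(G,V)=\{\xi\in E:\ |\xi(x)-\xi(y)|\le d_{\widehat G}(x,y)\text{ for all }x,y\in I\}.$$

An *itinerary* of a loop $\gamma$ is a sequence of pairs of terminals $(x_j,y_j)$ such that the images in $G$ of the geodesics $[x_j,y_j]\subset\widehat G$ concatenate to a loop homotopic to $\gamma$. This loop need not be immersed. An itinerary of a finite family of loops consists of one itinerary for each loop. An itinerary $W$ defines a seminorm on $E$:
$$W(\xi)=\sum_{(x,y)\in W}|\xi(x)-\xi(y)|,$$
where pairs are counted with multiplicity.

### 3.3. The key lemma

**Lemma 3.** Let $f:G\to G'$ be a composition of folds between graphs with unit edges. Let $V'$ be a cut system of $G'$ consisting of midpoints of edges. Let $\gamma$ be a finite family of loops in $G$, and let $W'$ be an itinerary of $f(\gamma)$. Suppose that, for some $c>0$,
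$$W'\le c\,Q_{L(G',V')}\quad\text{on }E.$$
Then there are a cut system $V$ of $G$ consisting of midpoints, and an itinerary $W$ of $\gamma$, such that
$$W\le c\,Q_{L(G,V)}\quad\text{on }E.$$

*Proof.* By induction we may assume that $f$ is a single fold. Say it identifies edges $e,e'$ that run from a vertex $v$ to vertices $u\ne u'$. The edges of $G'$ that miss $V'$ form a spanning tree $T'$. Since $f$ is a homotopy equivalence, a subgraph of $G$ that maps into $T'$ is a forest. Write $L'=L(G',V')$.

*Case 1: $f(e)\subset T'$.* Put $V=f^{-1}(V')$. The edges missing $V$ form a spanning forest of Euler characteristic one, so $V$ is a cut system. The induced map $\widehat G\to\widehat {G'}$ is 1-Lipschitz and preserves terminals. Hence $L'\subset L(G,V)$. The same pairs $W=W'$ form an itinerary of $\gamma$, and (Q1) finishes this case.

*Case 2: $f(e)$ contains a cut point*, say the first one. Label its terminals so that $1^-$ lies on the first half of $f(e)$.

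Remove from $G$ the interiors of $e$, of $e'$, and of the preimages of the other $n-1$ cut edges. What remains is a forest of Euler characteristic two. Identifying $u$ with $u'$ turns it into $T'$, so $u$ and $u'$ lie in different components. Exchanging $e$ and $e'$ if necessary, assume that $u$ lies in the component of $v$.

Let $V$ consist of the midpoint of $e$ and the preimages of the other cut points. This is a cut system, because $e'$ joins the two components. Write $L=L(G,V)$.

Cutting $\widehat G$ at the midpoint of $e'$ gives two trees. Let $Y_2$ be the one containing $u'$, and let $q$ be its new leaf. Let $Y_1$ be the other, with the first half of $e'$ deleted. The terminals split as $I=I_1\sqcup I_2$, with $1^-,1^+\in I_1$.

Let $Y^\pm$ be the tree obtained from $Y_1\sqcup Y_2$ by gluing $q$ to $1^\pm$. Let $L^\pm\subset E$ be the polytope defined by the distances between terminals in $Y^\pm$. Folding the first halves of $e,e'$ gives a map $\widehat G\to Y^-$. Folding their second halves gives a map $Y^+\to\widehat{G'}$. Both maps are 1-Lipschitz and preserve terminals. Thus
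$$L^-\subset L,\qquad L'\subset L^+. \tag{2}$$

Define linear isomorphisms
$$J^\pm:E\to(\mathbb R^{I_1}/\mathbb R\mathbf 1)\times\mathbb R^{I_2},\qquad J^\pm\xi=\big(\xi|_{I_1},\ \xi|_{I_2}-\xi(1^\pm)\big).$$
They preserve volume, as one sees by normalizing $\xi(1^\pm)=0$. In $Y^\pm$, every path from $I_1$ to $I_2$ passes through the terminal $1^\pm$. Therefore
$$J^+(L^+)=J^-(L^-)=L_1\times L_2=:B. \tag{3}$$
Here $L_1$ consists of the 1-Lipschitz functions on $I_1\subset Y_1$ modulo constants, and $L_2$ consists of the 1-Lipschitz functions on $I_2\cup\{q\}\subset Y_2$ that vanish at $q$.

Obtain $W$ from $W'$ as follows. Replace each pair $(x,y)\in I_1\times I_2$ by the two pairs $(x,1^+),(1^-,y)$. Replace each pair $(y,x)\in I_2\times I_1$ by $(y,1^-),(1^+,x)$. Keep all other pairs.

To see that $W$ is an itinerary of $\gamma$, fold only the first halves of $e,e'$ in $G$. In the resulting graph, the image of $[x,1^+][1^-,y]$ is homotopic, relative to its endpoints, to the image of $[x,1^+]_{Y_1}[q,y]_{Y_2}$. This is the geodesic from $x$ to $y$ in $Y^+$. In $G'$ it becomes homotopic to the image of $[x,y]_{\widehat{G'}}$. The same conclusion is immediate for pairs within $I_1$ or within $I_2$. So the loops described by $W$ map to $f(\gamma)$ up to homotopy, and hence they represent $\gamma$.

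Now let $\xi\in E$ and write $J^-\xi=(\xi_1,\xi_2)$. Put
$$\eta_1=(J^+)^{-1}(\xi_1,0),\qquad\eta_2=(J^+)^{-1}(0,\xi_2).$$
Thus $\eta_1$ equals $\xi$ on $I_1$ and the constant $\xi(1^+)$ on $I_2$. Likewise $\eta_2$ equals $0$ on $I_1$ and $\xi-\xi(1^-)$ on $I_2$.

We claim that $W(\xi)=W'(\eta_1)+W'(\eta_2)$. A pair of $W'$ within $I_1$ or within $I_2$ contributes $|\xi(x)-\xi(y)|$ to both sides. A pair with $x\in I_1$ and $y\in I_2$ contributes $|\xi(x)-\xi(1^+)|+|\xi(y)-\xi(1^-)|$ to both sides. This proves the claim.

By (2), (3), (Q1) and (Q2),
$$
\begin{aligned}
W(\xi)&\le c\,Q_{L^+}(\eta_1)+c\,Q_{L^+}(\eta_2)
=c\,Q_B(\xi_1,0)+c\,Q_B(0,\xi_2)\\
&=c\,Q_B(\xi_1,\xi_2)=c\,Q_{L^-}(\xi)\le c\,Q_L(\xi).\qquad∎
\end{aligned}
$$

## 4. The upper bounds in Theorems B, C and D

### 4.1. The free setting

Here $m:=\dim E=2n-1$. For an edge $s$ of $\widehat G$, let $\ell(s)$ be its length, and let $\mathbf 1_s\in E$ be the indicator function of the terminals on one side of $s$. A 1-Lipschitz function on the terminals extends to a 1-Lipschitz function on the vertices of $\widehat G$. Such a function is determined, modulo constants, by its increments along the edges. Therefore $L=L(G,V)$ is the Minkowski sum
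$$L=\sum_s\ell(s)\,[-\mathbf 1_s,\mathbf 1_s].$$
So $\operatorname{vol}L$ is a homogeneous polynomial of degree $m$ in the lengths $\ell(s)$, with partial derivatives $2Q_L(\mathbf 1_s)$. Euler's identity gives
$$\sum_s\ell(s)\,Q_L(\mathbf 1_s)=\frac m2\operatorname{vol}L. \tag{4}$$

Define
$$P(G)=\sup_V\operatorname{vol}L(G,V).$$
There are finitely many choices of cut edges, and for each choice the volume is a polynomial in the edge lengths and the relative positions of the cut points. So $P$ is finite, positive, and continuous in the edge lengths of a fixed graph. It is homogeneous of degree $m$ and does not depend on the marking.

**Proposition 4.** For all marked metric graphs $G,H$,
$$\Lambda(H,G)\le(2n-1)\,\Lambda(G,H)^{2n-2}\,\frac{P(G)}{P(H)}.$$

*Proof.* First suppose that $G$ and $H$ are subdivided into unit edges and that some marking-preserving map $G\to H$ sends edges to edges. Let $V'$ be a cut system of midpoints in $H$, and put $L'=L(H,V')$. Cutting the immersed loop $\gamma$ in $H$ at $V'$ gives an itinerary $W'$ with
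$$\sum_{(x,y)\in W'}d_{\widehat H}(x,y)=\ell_H(\gamma).$$

For $\zeta\in L'$, the difference $\zeta(x)-\zeta(y)$ lies in an interval of length $2d_{\widehat H}(x,y)$. So (Q3) gives
$$|\xi(x)-\xi(y)|\operatorname{vol}L'\le2\,d_{\widehat H}(x,y)\,Q_{L'}(\xi).$$
Summing over $W'$, we get $W'\le c\,Q_{L'}$ with $c=2\ell_H(\gamma)/\operatorname{vol}L'$.

By (F3), Lemma 3 applies and provides $V$ and $W$. The loop described by $W$ has length $\sum_s\ell(s)W(\mathbf 1_s)$. By (4),
$$\ell_G(\gamma)\le c\,\frac m2\operatorname{vol}L(G,V)\le m\,\ell_H(\gamma)\,\frac{P(G)}{\operatorname{vol}L(H,V')}. \tag{5}$$

Now let $G,H$ be arbitrary. By homogeneity we may assume $\Lambda(G,H)=1$. For a large integer $k$, form $H_k$ by replacing each edge of $H$, of length $l$, by a path of $\lfloor kl\rfloor$ unit edges. By (F1) there is a marking-preserving $k$-Lipschitz map $G\to H_k$.

Move the images of vertices to nearest vertices and tighten. An edge of $G$ of length $l$ now maps to an edge path of length at most $kl+1$. Insert backtracks until this length lies in $[kl-1,kl+1]$. Subdividing $G$ accordingly gives a graph $G_k$ with unit edges, and a map $G_k\to H_k$ that sends edges to edges.

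The edge lengths of $G_k/k$ and $H_k/k$ converge to those of $G$ and $H$. Every cut system of $H$ is a limit of cut systems of midpoints in $H_k/k$. Inequality (5) is invariant under rescaling both graphs by the same factor, so it passes to the limit. Thus (5) holds for $G$, $H$ and every $V'$. Optimizing over $V'$ and $\gamma$ proves the proposition. ∎

This gives the inequality in Theorem B, with $\Psi'=-\log P$.

We check that $\Psi'$ is bounded on the $\varepsilon$-thick part. Volume one gives $P\le2^m$. For a lower bound, choose a spanning tree of minimal length. Each remaining edge is a longest edge of the cycle it closes, so it has length at least $\delta=\varepsilon/(3n-3)$. Cut these edges at their midpoints. Distinct terminals are then at distance at least $\delta$, so $P\ge\delta^m$.

Next apply Proposition 4 to the rose $R$ with unit petals and its translate $R\Phi$. Since $P$ does not depend on the marking,
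$$\Lambda(\Phi^{-1})\le(2n-1)\,\Lambda(\Phi)^{2n-2}. \tag{6}$$
Applying (6) to $\Phi^k$ and taking $k$-th roots gives $\lambda(\Phi^{-1})\le\lambda(\Phi)^{2n-2}$.

Finally, $\Lambda(\Phi)\le\|\Phi\|\le n(\Lambda(\Phi)+1)$. For the second inequality, take a map as in (F1) and move the image of the vertex to the vertex, along a path of length at most $1/2$. So (6) gives $\beta_n(N)=O(N^{2n-2})$.

### 4.2. The based setting

Let $G$ be the rose whose $i$-th petal is subdivided into $N_i$ unit edges, and let $G\to R$ be the map that spells $\phi(a_i)$ along that petal. Normalize $\xi(*)=0$, so that $E=\mathbb R^{2n}$.

Cut $R$ at the midpoints of its petals. Then $L'=[-\frac12,\frac12]^{2n}$. The family $a_1,\dots,a_n$ has the itinerary $W'$ consisting of the pairs $(*,j^-),(j^+,*)$, and
$$W'(\xi)=\sum_x|\xi(x)|=Q_{L'}(\xi).$$
Lemma 3 gives a cut system $V$ of $G$ and an itinerary $W$ of the family $\phi^{-1}(a_1),\dots,\phi^{-1}(a_n)$ with $W\le Q_L$, where $L=L(G,V)$.

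The set $V$ has one point on each petal. So $\widehat G$ is a star with centre $*$, and $L=\prod_x[-r_x,r_x]$, where $r_x$ is the length of the leg ending at $x$. Let $x,x'$ be the two terminals on petal $i$, with $r_{x'}\le r_x$. Then $r_x+r_{x'}=N_i$, so $2r_{x'}\le N_i$ and $4r_xr_{x'}\le N_i^2$.

The loops described by $W$ cross an interior point of the leg of $x$ exactly $W(\mathbf 1_{\{x\}})$ times. So the total number of letters $a_i^{\pm1}$ in the reduced words $\phi^{-1}(a_1),\dots,\phi^{-1}(a_n)$ is at most
$$Q_L(\mathbf 1_{\{x\}})=\prod_{y\ne x,*}2r_y\le N_i\prod_{k\ne i}N_k^2.$$
Summing over $i$ proves the inequality in Theorem D. In particular $\alpha_n(N)=O(N^{2n-1})$.

## 5. The lower bounds in Theorems B and D

Let $n\ge3$ and $K\ge2$. Implied constants are independent of $K$. Define automorphisms, each fixing the generators not listed:
$$
\begin{aligned}
\sigma_j&:\ a_j\mapsto(a_{j-1}a_1)^K\,a_j\,(a_{j-1}a_1)^{-K}&&(3\le j\le n),\\
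\sigma_2&:\ a_2\mapsto a_3a_1^K\,a_2\,a_1^{-K}a_3^{-1},\\
\tau_i&:\ a_i\mapsto a_ia_{i+1}^K&&(1\le i\le n-1).
\end{aligned}
$$
Put $\sigma=\sigma_2\sigma_3\cdots\sigma_n$, $\tau=\tau_{n-1}\cdots\tau_1$ and $\psi_K=\tau\sigma$. The rightmost factor acts first.

**Lemma 5.** $\|\psi_K\|=O(K^{2n-2})$ and $\|\psi_K^{-1}\|=O(K)$.

*Proof.* There are $2n-2$ factors, each of norm $O(K)$. This gives the first bound.

For the second, we have $\sigma^{-1}(a_1)=a_1$ and $\sigma^{-1}(a_j)=\sigma_j^{-1}(a_j)$ for $j\ge3$. Also $\sigma^{-1}(a_2)=g^{-1}a_2g$ with $g=\sigma_3^{-1}(a_3)a_1^K$. So $\sigma^{-1}$ conjugates each generator by a word of length $O(K)$. Hence both $\sigma^{-1}(a_j)$ and $\sigma^{-1}(a_j^{-K})$ have length $O(K)$.

Finally, $\tau^{-1}(a_i)=a_ia_{i+1}^{-K}$ for $i<n$ and $\tau^{-1}(a_n)=a_n$. Since $\psi_K^{-1}=\sigma^{-1}\tau^{-1}$, the bound follows. ∎

Call a word, or a cyclic word, *alternating* if its letters alternate between the sets $\{a_1^{\pm1}\}$ and $\{a_j^{\pm1}:j\ge2\}$. Such a word is reduced.

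**Lemma 6.** Let $u$ be an alternating word, or cyclic word, with $s$ letters $a_n^{\pm1}$. Then the reduced word, or cyclic word, $\psi_K(u)$ contains at least $sK^{2n-3}$ disjoint subwords $a_n^{\pm K}$.

*Proof.* For $j\ge3$, the word $\sigma_j(a_j^{\pm1})$ is alternating. It begins and ends with letters $a_{j-1}^{\pm1}$, and it contains $2K$ such letters. So $\sigma_3\cdots\sigma_n(u)$ is alternating and has at least $s(2K)^{n-2}$ letters $a_2^{\pm1}$.

The neighbours of these letters are $a_1^{\pm1}$, so applying $\sigma_2$ causes no cancellation. Hence $\sigma(u)$ has at least $2s(2K)^{n-2}$ disjoint subwords $a_1^{\pm K}$.

Neither $\tau_i$ nor $\tau_i^{-1}$ can increase the number of letters $a_i^{\pm1}$ in a reduced word or cyclic word. So no such letter cancels when $\tau_i$ is applied. Each subword $a_i^{\pm K}$ therefore yields $K-1$ surviving subwords $a_{i+1}^{\pm K}$, lying between its letters. After applying $\tau_1,\dots,\tau_{n-1}$ in turn, the number of disjoint subwords $a_n^{\pm K}$ is at least
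$$2s(2K)^{n-2}(K-1)^{n-1}\ge sK^{2n-3}.\qquad∎$$

Put $\gamma=a_1a_n$. Lemma 6 gives $|\psi_K(\gamma)|_c\ge K^{2n-2}$. So
$$\|[\psi_K]\|\ge\Lambda([\psi_K])\ge\tfrac12K^{2n-2},\qquad \Lambda([\psi_K]^{-1})\le\|\psi_K^{-1}\|=O(K).$$
This proves the optimality in Theorem B, on the orbit of the rose. Taking $K$ proportional to $N$ gives $\beta_n(N)\gtrsim N^{2n-2}$.

Next put $\psi_K'(w)=\psi_K(\gamma^Kw\gamma^{-K})$. Its inverse is $w\mapsto\gamma^{-K}\psi_K^{-1}(w)\gamma^K$, which has norm $O(K)$. The word $\gamma^Ka_1\gamma^{-K}$ is alternating, with $2K$ letters $a_n^{\pm1}$. By Lemma 6, $|\psi_K'(a_1)|\ge2K^{2n-1}$. Hence $\alpha_n(N)\gtrsim N^{2n-1}$.

This completes the proofs of Theorems B and D. ∎

## 6. The lower bound in Theorem C

Let $n\ge3$. We compose $\psi_K$ with a fixed automorphism $h$, chosen so that the result is fully irreducible and its growth persists under iteration.

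### 6.1. Full irreducibility

Let $k_0$ bound the orders of all roots of unity of degree at most $n^2$ over $\mathbb Q$. Choose a prime $p>k_0^2$ and an element $\zeta\in\mathbb F_{p^n}^\times$ of order $(p^n-1)/(p-1)$. Then $\zeta$ has norm one.

For $1\le k\le k_0$, the order of $\zeta^k$ is at least $p^{n-1}/k_0>p^{n/2}$. So $\zeta^k$ lies in no proper subfield.

Choose an $\mathbb F_p$-basis $e_1,\dots,e_n$ of $\mathbb F_{p^n}$ with $e_n=1$ and $e_1=\zeta-1$. Multiplication by $\zeta$ is a matrix $S\in SL_n(\mathbb F_p)$ with $Se_n=e_1+e_n$. The characteristic polynomial of $S^k$ is irreducible for $1\le k\le k_0$.

**Lemma 7.** Every automorphism that induces $S$ on $H_1(F_n;\mathbb F_p)$ is fully irreducible.

*Proof.* Let $M$ be its matrix on $H_1(F_n;\mathbb Z)$. For $1\le k\le k_0$ the characteristic polynomial of $M^k$ is irreducible over $\mathbb Q$, so it has distinct roots. A ratio of two distinct eigenvalues of $M$ has degree at most $n^2$, so by the choice of $k_0$ it is not a root of unity.

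Thus for every $k\ge1$ the eigenvalues of $M^k$ are distinct and Galois conjugate. Hence $M^k$ preserves no nonzero proper rational subspace. A periodic conjugacy class of nontrivial proper free factors would give such a subspace. ∎

The stabilizer of $e_n$ in $SL_n(\mathbb F_p)$ is generated by the transvections $e_i\mapsto e_i+e_j$ with $i\ne n$ and $j\ne i$. These lift to Nielsen automorphisms that fix $a_n$. Following a suitable product of them by $a_n\mapsto a_1a_n$, we obtain $h\in\operatorname{Aut}(F_n)$ that induces $S$ and satisfies $h(a_n)=\gamma$.

Let $K$ be a multiple of $p$. Then $\psi_K$ acts trivially on $H_1(F_n;\mathbb F_p)$. By Lemma 7, $\theta_K=h\psi_K$ is fully irreducible. By Lemma 5,
$$\|\theta_K\|=O(K^{2n-2}),\qquad 1<\lambda([\theta_K]^{-1})\le\|\theta_K^{-1}\|=O(K). \tag{7}$$

### 6.2. The expansion factor

By (7), we can fix an integer $r$ such that $2n\|\theta_K\|/r\le K^{2n-2}/8$ for all $K$. Put $z=\gamma^r$, a word of length $2r$.

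For a nontrivial reduced word $v$, let $\nu_v(u)$ be the largest number of disjoint occurrences of $v^{\pm1}$ in the reduced word $u$. For every automorphism $\alpha$,
$$\nu_z(\alpha(u))\ge\nu_v(u)\Big(\nu_z(\alpha(v))-\frac{2n\|\alpha\|}{r}-4\Big). \tag{8}$$
To see this, split $u$ at the ends of $\nu_v(u)$ disjoint occurrences of $v^{\pm1}$. Multiply the images of the pieces from left to right. There are at most $2\nu_v(u)$ multiplications. By (F4), each destroys at most $2\big(n\|\alpha\|/(2r)+1\big)$ disjoint occurrences of $z^{\pm1}$. This proves (8).

Lemma 6, applied to the cyclic word $z$, gives $\nu_{a_n^K}(\psi_K(z))\ge rK^{2n-3}-1$. Also $h(a_n^K)=\gamma^K$ contains $\lfloor K/r\rfloor$ disjoint copies of $z$. Apply (8) with $\alpha=h$, $v=a_n^K$ and $u=\psi_K(z)$. For large $K$ this gives
$$\nu_z(\theta_K(z))\ge(rK^{2n-3}-1)\big(K/r-O(1)\big)\ge\tfrac12K^{2n-2}.$$

Now apply (8) with $\alpha=\theta_K$ and $v=z$. For large $K$ and every $u$,
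$$\nu_z(\theta_K(u))\ge\tfrac14K^{2n-2}\,\nu_z(u).$$
Hence $|\theta_K^k(z)|\ge(K^{2n-2}/4)^k$ for all $k\ge1$.

Put $\lambda=\lambda([\theta_K])>1$. By [BH], $[\theta_K]$ is represented by a $\lambda$-Lipschitz train track map. So the lengths $l_k$ of the tight based loops representing $\theta_K^k(z)$ in its graph satisfy $l_{k+1}\le\lambda l_k+b$, where the constant $b$ accounts for a path from the base point to its image. For fixed $K$, it follows that $|\theta_K^k(z)|$ is at most a constant times $\lambda^k$. Therefore $\lambda\ge K^{2n-2}/4$.

Together with (7), this gives
$$C_n\ge\frac{\log\lambda([\theta_K])}{\log\lambda([\theta_K]^{-1})}\ge\frac{(2n-2)\log K-\log4}{\log K+O(1)}.$$
Letting $K\to\infty$ through multiples of $p$ yields $C_n\ge2n-2$. The opposite inequality was proved in §4.1. This completes the proof of Theorem C. ∎
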